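\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,dsfont,esint,enumerate}
\usepackage[T1]{fontenc}
\usepackage[body={15cm,21.5cm},centering]{geometry}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\Pm}{\mathbb P}
\newcommand{\Qm}{\mathbb Q}
\newcommand{\Md}{\mathbb M}
\newcommand{\Xc}{\mathcal X}
\newcommand{\Ic}{\mathcal I}
\newcommand{\Qc}{\mathcal Q}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Aa}{\boldsymbol a}
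\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Ld}{\operatorname{L}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}

\title[Large deviations in stochastic homogenization]{Large deviations and Cram\'er asymptotics\\ in stochastic homogenization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For elliptic equations with short-range random coefficients oscillating on scale $\e$, averages of solutions typically fluctuate at order $\e^{d/2}$, as described by the theory of the homogenization commutator. We determine the probability of larger deviations, up to order one, for uniformly elliptic, possibly non-symmetric coefficients with a finite range of dependence, in any dimension and at any contrast. First, the coefficient field satisfies a large deviation principle in the topology of H-convergence, with speed $\e^{-d}$ and a local rate $\int I(A(x))\,dx$. This yields large deviation principles for fields and fluxes. Second, $I$ is convex after an explicit change of variables, and its Hessian at the homogenized matrix is the inverse of the covariance of the commutator when the latter is non-degenerate. Third, non-degenerate averages of solutions have Gaussian tails: with relative error $o(1)$ up to $\e^{-\alpha}$ standard deviations for any $\alpha<\frac d6$, and on the logarithmic scale in the whole regime of moderate deviations.
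\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Aa$ be a random coefficient field on $\R^d$, $d\ge1$, with values in the compact convex set
\[
\Md:=\big\{A\in\R^{d\times d}:\ \xi\cdot A\xi\ge\lambda|\xi|^2\text{ and }\xi\cdot A\xi\ge|A\xi|^2\text{ for all }\xi\in\R^d\big\},
\]
where $0<\lambda\le1$. Up to a constant factor, this covers every bounded uniformly elliptic field. We assume that the law of $\Aa$ is invariant under integer translations and has a finite range of dependence: for some $L_0\in\N$, the restrictions of $\Aa$ to two Borel sets at distance at least $L_0$ are independent. Random checkerboards and Poisson inclusions of bounded size are the model examples. Set $\Aa_\e:=\Aa(\frac\cdot\e)$. Given $f\in C_c^\infty(\R^d)^d$, let $u_\e,\bar u\in\dot H^1(\R^d)$ solve
\begin{equation}\label{eq:pde}
-\nabla\cdot\Aa_\e\nabla u_\e=\nabla\cdot f,\qquad-\nabla\cdot\bar\Aa\nabla\bar u=\nabla\cdot f,
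\end{equation}
where $\bar\Aa\in\Md$ is the homogenized matrix. The almost sure convergence $\nabla u_\e\rightharpoonup\nabla\bar u$, due to Kozlov~\cite{Ko} and Papanicolaou and Varadhan~\cite{PV}, is a law of large numbers.

The structure of the corresponding central limit theorem was uncovered by Duerinckx, Gloria, and Otto~\cite{DGO1,DGO2}. The fluctuations of the field and of the flux are deterministic projections of those of the \emph{homogenization commutator} $(\Aa_\e-\bar\Aa)\nabla u_\e$. For short-range coefficients, the latter behave like $\e^{d/2}$ times a matrix-valued white noise applied to $\nabla\bar u$. Typical fluctuations are thus encoded in one tensor $\Qc$, the covariance of that noise. An important motivation for this theory is uncertainty quantification, where one needs the probability that an observable exceeds a given tolerance. Once the tolerance is much larger than $\e^{d/2}$, the central limit theorem no longer determines this probability. The present article treats these larger deviations. We establish three properties.
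\begin{enumerate}[(I)]
\item \emph{Large deviations have a local cost.} There is a function $I:\Md\to[0,\infty]$ such that, for any coefficient field $A$,
\[
\Pm\big[\Aa_\e\text{ is close to $A$ in the sense of H-convergence}\big]\approx\exp\Big(-\e^{-d}\int_{\R^d}I(A(x))\,dx\Big).
\]
The exponential cost of a rare event for the solution, in any domain, is then the value of an optimal design problem with cost density $I$.
\smallskip
\item \emph{Gaussian tails persist up to the large deviation regime.} Let $\Phi_\e$ be a smooth spatial average of the field, the flux, or the commutator, with non-degenerate limiting variance, and let $\Psi(x):=(2\pi)^{-1/2}\int_x^\infty e^{-y^2/2}dy$. Then
\[
\Pm\big[\Phi_\e-\E[\Phi_\e]\ge x\Var[\Phi_\e]^{1/2}\big]=(1+o(1))\,\Psi(x)\qquad\text{for }0\le x\le\e^{-\alpha},\ \alpha<\tfrac d6,
\]
and the logarithms of both sides remain equivalent for $x=o(\e^{-d/2})$. For sums of $\e^{-d}$ independent skewed variables, $\frac d6$ and $\frac d2$ are the thresholds in Cram\'er's theorem~\cite{Cr,Pe}.
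\smallskip
\item \emph{The function $I$ contains both $\bar\Aa$ and $\Qc$.} It vanishes only at $\bar\Aa$, and if $\Qc$ is non-degenerate, then for all $\eta>0$,
\[
I(\bar\Aa+B)=\tfrac12B:\Qc^{-1}B+O(|B|^{3-\eta}).
\]
For a checkerboard with finitely many phases, the set where $I$ is finite is the G-closure of the phases.
\end{enumerate}

Let us explain why the existing theory does not give these results. Under an exponential tilt by an observable, the coefficients interact through many-body forces with the non-integrable decay $|x|^{-d}$, so that the large deviation theory for summable interactions does not apply. Moreover, the error in the two-scale expansion of the commutator is controlled in~\cite{DGO2} by stretched exponential moments, which do not exclude that it dominates on the rare events in question. For (I), we use a subadditive quantity that measures the distance to an arbitrary matrix, rather than to $\bar\Aa$. For (II) and (III), we use an exact identity that expresses the commutator through its coarse-grained version on an arbitrary scale. The remainder is quadratic for \emph{every} realization of the coefficients, and the scale can be adapted to the size of the deviation. No large-scale regularity theory is needed.

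\medskip
We end with the relation to earlier work. In dimension one, where solutions are explicit, large deviations were studied by Bal, Ghanem, and Langmore~\cite{BGL}. For $d\ge2$ and short-range coefficients, we know of no earlier large deviation principle, nor of matching upper and lower tail bounds in the ranges of~(II). Central limit theorems were proved in various settings in~\cite{No,GN,GuM,DGO1,AKM,GO,DFG}. Upper bounds on tails with nearly optimal exponents and unspecified constants are due to Armstrong and Smart~\cite{AS}, Armstrong, Kuusi, and Mourrat~\cite{AKM,AKMbook}, and Gloria and Otto~\cite{GO}. Fischer~\cite{Fi} obtained a normal approximation and a moderate deviation upper bound for representative volume approximations.

Several of our tools have well-known ancestors. The subadditive quantity is a least-squares variant of those in~\cite{DM,AS,AKMbook}, and we use it in the manner of Ruelle and Lanford, see~\cite{DZ}. The change of variables that makes $I$ convex is Milton's linearization of the lamination formula~\cite{Mi}. The commutator operator is the $T$-matrix of multiple scattering theory~\cite{DeZ}. The improvement of fluctuation bounds through additivity up to a quadratic error is the mechanism of~\cite{AKM}; see also~\cite{GO}. Proposition~\ref{prop:scaling} below is an estimate of the type proved in those works, and we include a proof adapted to our quantities.

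\section{Main results and structure of the proof}

\subsection{Notation and statement of the main results}

The constants in $\lesssim$ and $O(\cdot)$ may depend on $d,\lambda$, the law of $\Aa$, and any parameters shown as subscripts. Matrices carry the Frobenius product $:$ and norm $|\cdot|$. The scalar product and norm of $\Ld^2(\R^d)$ are $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$. We write $Q_L:=(0,L)^d$ and $\|X\|_{\psi_2}:=\inf\{s>0:\E[e^{|X|^2/s^2}]\le2\}$.

Let $\Xc$ be the set of measurable fields $\R^d\to\Md$, with the topology of H-convergence on all bounded open sets. We use the following classical facts~\cite{Ta,JKO}. The space $\Xc$ is compact and metrizable. H-convergence is local, preserves symmetry, and is implied by convergence in $\Ld^2_{\rm loc}$. By the div-curl lemma, if $A_k\to A$ in $\Xc$ and $U$ is open, then
\begin{equation}\label{eq:H}
\left.\begin{array}{l}E_k\rightharpoonup E\text{ in }\Ld^2(U)^d,\\ \nabla\times E_k,\ \nabla\cdot A_kE_k\text{ precompact in }H^{-1}_{\rm loc}(U)\end{array}\right\}\quad\Longrightarrow\quad A_kE_k\rightharpoonup AE.
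\end{equation}
Finally, $\Aa_\e\to\bar\Aa$ in $\Xc$ almost surely, and likewise for any stationary ergodic law.

For a cube $Q$, a field $A\in\Xc$, and a matrix $A_0\in\Md$, define
\[
D(A,A_0;Q):=\sum_{i=1}^d\inf_{v,h}\int_Q|A(e_i+\nabla v)-A_0e_i-h|^2,
\]
where $v\in H^1_0(Q)$ and $h\in\Ld^2(Q)^d$ is orthogonal to $\nabla H^1(Q)$. With $L$ running through the integers, set
\begin{equation}\label{eq:I}
I_\delta(A_0):=\liminf_{L\uparrow\infty}\,-L^{-d}\log\Pm\big[D(\Aa,A_0;Q_L)\le\delta^2L^d\big],\qquad I:=\sup_{\delta>0}I_\delta.
\end{equation}

\begin{theor}[Large deviation principle]\label{th:ldp}
The function $I$ is lower semicontinuous on $\Md$, with $I(\bar\Aa)=0$, and $\Ic(A):=\int_{\R^d}I(A(x))\,dx$ is lower semicontinuous on $\Xc$. For every open set $\Oc\subset\Xc$ and every closed set $\mathcal C\subset\Xc$,
\[
\liminf_{\e\downarrow0}\e^d\log\Pm[\Aa_\e\in\Oc]\ge-\inf_\Oc\Ic,\qquad\limsup_{\e\downarrow0}\e^d\log\Pm[\Aa_\e\in\mathcal C]\le-\inf_{\mathcal C}\Ic.
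\]
\end{theor}

\begin{cor}[Fields and fluxes]\label{cor:ldp}
Let $U$ be a bounded open set, let $f\in\Ld^2(U)^d$, and let $u_\e\in H^1_0(U)$ solve $-\nabla\cdot\Aa_\e\nabla u_\e=\nabla\cdot f$. Then $(\nabla u_\e,\Aa_\e\nabla u_\e)$ satisfies a large deviation principle in the weak topology of $\Ld^2(U)^{2d}$, with speed $\e^{-d}$. The rate at $(E,q)$ is
\[
\int_U\inf\big\{I(A):A\in\Md,\ AE(x)=q(x)\big\}\,dx
\]
if $E\in\nabla H^1_0(U)$ and $\nabla\cdot(q+f)=0$, and it is infinite otherwise.
\end{cor}

We turn to smaller deviations. We identify Fourier multipliers with their symbols, and we set, for $A\in\Xc$,
\[
\Gamma(\xi):=\frac{\xi\otimes\xi}{\xi\cdot\bar\Aa\xi},\qquad T(A):=B(1+\Gamma B)^{-1},\qquad B:=A-\bar\Aa.
\]
By Lemma~\ref{lem:T} below, $T(A)$ is a bounded operator on $\Ld^2(\R^d)^d$. It acts on matrix fields column by column, and vector fields are viewed as matrix fields with one nonzero column. We consider the observables
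\begin{equation}\label{eq:Phi}
\Phi_\e:=\langle G,T(\Aa_\e)F\rangle,\qquad F,G\in\Ld^2(\R^d)^{d\times d}.
\end{equation}
Equations~\eqref{eq:pde} give $\nabla u_\e=\nabla\bar u-\Gamma(\Aa_\e-\bar\Aa)\nabla u_\e$, so that $T(\Aa_\e)\nabla\bar u$ is the commutator. Hence, for $g\in C_c^\infty(\R^d)^d$, the three quantities
\[
\int g\cdot(\Aa_\e-\bar\Aa)\nabla u_\e,\qquad\int g\cdot(\nabla u_\e-\nabla\bar u),\qquad\int g\cdot(\Aa_\e\nabla u_\e-\bar\Aa\nabla\bar u)
\]
are of the form~\eqref{eq:Phi}, with $F=\nabla\bar u=-\Gamma f$ and with $G=g$, $-\Gamma g$, and $g-\Gamma\bar\Aa^Tg$, respectively. These test fields belong to $H^\infty:=\bigcap_sH^s(\R^d)^{d\times d}$.

\begin{theor}[Cram\'er asymptotics]\label{th:cramer}
There is a nonnegative quadratic form $\Qc$ on $\R^{d\times d}$ such that, for all $F,G\in H^\infty$,
\begin{equation}\label{eq:var}
\lim_{\e\downarrow0}\e^{-d}\Var[\Phi_\e]=\sigma^2:=\int_{\R^d}(GF^T):\Qc\,(GF^T).
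\end{equation}
If $\sigma>0$, then for all $0<\eta\le\frac1{10}$ there is $C<\infty$ such that, for all $\e>0$ and $x\ge0$ with $\delta:=(1+x)\e^{d/2}\le\frac1C$,
\begin{equation}\label{eq:cramer}
\bigg|\log\frac{\Pm\big[\Phi_\e-\E[\Phi_\e]\ge x\Var[\Phi_\e]^{1/2}\big]}{\Psi(x)}\bigg|\le C\big(\delta^\eta+x^2\delta^{1-5\eta}\big).
\end{equation}
\end{theor}

Taking $\eta$ small gives both assertions in~(II). Lower tails follow by replacing $G$ by $-G$. To describe the function $I$, we define, for a matrix $A=\bar\Aa+B$ with $A_{11}>0$,
\begin{equation}\label{eq:W}
W(A):=B\big(\Id+\Gamma(e_1)B\big)^{-1}=B-\frac{Be_1\otimes B^Te_1}{A_{11}}.
\end{equation}
This map is injective, since $\Id-\Gamma(e_1)W(A)=(\Id+\Gamma(e_1)B)^{-1}$. Let $\mathbb S$ be the space of symmetric matrices if $\Aa$ is symmetric, and $\mathbb S:=\R^{d\times d}$ otherwise.

\begin{theor}[Structure of the rate function]\label{th:rate}\mbox{}
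\begin{enumerate}[(i)]
\item \emph{Convexity:} The function $J:=I\circ W^{-1}$, extended by $\infty$ outside $W(\Md)$, is convex. In addition, $I(A)\gtrsim|A-\bar\Aa|^2$.
\item \emph{Gaussian regime:} For all $\eta>0$, the Legendre transform of $J$ satisfies
\[
J^*(Z)=\tfrac12Z:\Qc Z+O_\eta(|Z|^{3-\eta})\qquad\text{as }Z\to0.
\]
If $\Qc$ is positive definite on $\mathbb S$, with inverse $\Qc^{-1}$ on that space, then
\[
I(\bar\Aa+B)=\tfrac12B:\Qc^{-1}B+O_\eta(|B|^{3-\eta})\qquad\text{as }B\to0\text{ in }\mathbb S.
\]
\item \emph{Entropy formula:} Let $\Aa$ be a checkerboard, that is, constant on unit lattice cubes with i.i.d.\ values. Then
\[
I(A)=\lim_{\delta\downarrow0}\ \inf\big\{\mathrm h(\Qm):|\bar\Aa(\Qm)-A|\le\delta\big\},
\]
where $\Qm$ runs through stationary ergodic laws on $\Md^{\Z^d}$, $\bar\Aa(\Qm)$ is the homogenized matrix, and $\mathrm h(\Qm)$ is the relative entropy per site with respect to the law of $\Aa$. If the single-site law has finite support $\mathbb K$, then $\{I<\infty\}$ is the G-closure of~$\mathbb K$, that is, the set of constant H-limits on $Q_1$ of $\mathbb K$-valued fields.
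\end{enumerate}
\end{theor}

\begin{rem}\label{rem:main}\mbox{}
\begin{itemize}
\item For a non-trivial checkerboard with two isotropic phases, we prove in Section~\ref{sec:rate} that $Z:\Qc Z\gtrsim(\tr Z)^2$. In that case, \eqref{eq:cramer} applies as soon as $G:F\not\equiv0$.
\item For $d=1$ we have $W(\Aa)=\bar\Aa(1-\bar\Aa/\Aa)$, which is the standard homogenization commutator of~\cite{DGO2}.
\item We do not reach the endpoint $\eta=0$, and we do not prove that $I$ is smooth or strictly convex in a full neighborhood of $\bar\Aa$. The algebraically correlated fields of~\cite{DGO2} are not covered.
\end{itemize}
\end{rem}

\subsection{Structure of the proof}

Theorem~\ref{th:ldp} rests on the fact that $D$ is local and detects H-convergence, uniformly in the number of cubes that are glued together.

\begin{lem}[Cell functional]\label{lem:D}
Let $Q$ be a cube, $A_0,A_1\in\Md$, and $A_k\to A$ in $\Xc$.
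\begin{enumerate}[(i)]
\item We have $|D(A,A_0;Q)^{1/2}-D(A,A_1;Q)^{1/2}|\le|A_0-A_1||Q|^{1/2}$. For any finite family $\mathcal P$ of disjoint subcubes of $Q$,
\[
D(A,A_0;Q)\le D(A,A_0;\mathcal P):=\sum_{Q'\in\mathcal P}D(A,A_0;Q')+4d\,\big|Q\setminus\textstyle\bigcup\mathcal P\big|.
\]
\item $\limsup_kD(A_k,A_0;Q)\le\int_Q|A-A_0|^2$.
\item If $\mathcal P_k$ are such families and the largest diameter in $\mathcal P_k$ tends to zero, then
$\int_Q|A-A_0|^2\lesssim\liminf_kD(A_k,A_0;\mathcal P_k)$.
\end{enumerate}
\end{lem}

For the other results, we coarse-grain the commutator by removing low frequencies from~$\Gamma$. Fix an even $\chi\in C_c^\infty(\R^d;[0,1])$, equal to $1$ for $|\xi|\le\frac12$ and to $0$ for $|\xi|\ge1$. Set $\chi_\ell(\xi):=\chi(\ell\xi)$, $\chi_\infty:=0$, and
\[
\Gamma_\ell:=(1-\chi_\ell)\Gamma,\qquad T_\ell(A):=B(1+\Gamma_\ell B)^{-1},\qquad T_\ell:=T_\ell(\Aa).
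\]
Let $\varphi$ be the Schwartz function with Fourier transform $\chi_{1/2}$, and $\varphi_j^\ell:=\varphi(\frac\cdot\ell-j)$. For $\ell,r\in\N$ and $j,k\in\Z^d$, define random matrices by
\begin{gather*}
e\cdot t^\ell_{jk}e':=\ell^{-d}\langle\varphi^\ell_je,T_\ell(\varphi^\ell_ke')\rangle,\qquad n^\ell_{jk}:=t^\ell_{jk}-\E[t^\ell_{jk}],\\
n^{\ell,r}_{jk}:=\mathds1_{|j-k|\le r}\,\E\big[n^\ell_{jk}\,\big|\,\Aa|_{\{|x-\ell j|<r\ell\}}\big].
\end{gather*}
These arrays are stationary under joint shifts of $j$ and $k$. Their mean and their fluctuations are measured by
\[
M_\ell(\xi):=\sum_k\E[t^\ell_{0k}]\,e^{i\ell k\cdot\xi},\qquad\omega(\ell):=\sup_k\|n^\ell_{0k}\|_{\psi_2}.
\]

\begin{lem}[Coarse-grained commutators]\label{lem:T}\mbox{}
\begin{enumerate}[(i)]
\item For $A\in\Xc$ and $1\le\ell\le\infty$, the operator $T_\ell(A)$ is well defined, with norm $\lesssim1$. For $F,G\in\Ld^2$, the map $A\mapsto\langle G,T_\ell(A)F\rangle$ is continuous on $\Xc$.
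\item For all $\beta<\infty$, almost surely,
\[
|t^\ell_{jk}|\lesssim_\beta(1+|j-k|)^{-\beta},\qquad|n^\ell_{jk}-n^{\ell,r}_{jk}|\lesssim_\beta(r+|j-k|)^{-\beta}.
\]
\item $\omega(\ell)+\sup_\xi|M_\ell(\xi)|\to0$ as $\ell\uparrow\infty$.
\end{enumerate}
\end{lem}

Let $\Hc_\ell$ be the space of real $\Ld^2$ matrix fields with Fourier support in $\{|\xi|\le\frac1\ell\}$. For $F\in\Hc_\ell$ we write $F_j:=F(\ell j)$. Set $N_\ell:=\chi_{\ell/2}(T_\ell-\E[T_\ell])\chi_{\ell/2}$. The following identity links any two scales.

\begin{lem}[Representation formula]\label{lem:rep}
Let $\ell\in\N$, $\ell\le\ell'\le\infty$, and $\Delta:=\Gamma_{\ell'}-\Gamma_\ell$. For $F,G\in\Hc_\ell$, set $F^\sharp:=(1+\Delta M_\ell)F$ and $G^\sharp:=(1+\Delta M_\ell^*)G$. Then
\begin{equation}\label{eq:rep}
\langle G^\sharp,T_{\ell'}F^\sharp\rangle=\langle G^\sharp,M_\ell F\rangle+\langle G,N_\ell F\rangle-\big\langle N_\ell^*G,(\Delta-\Delta T_{\ell'}\Delta)N_\ell F\big\rangle.
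\end{equation}
Moreover, $\E\langle G,T_\ell F\rangle=\langle G,M_\ell F\rangle$ and
\begin{equation}\label{eq:sample}
\langle G,N_\ell F\rangle=\ell^d\sum_{j,k}G_j:n^\ell_{jk}F_k,\qquad\|N_\ell F\|^2=\ell^d\sum_j\Big|\sum_kn^\ell_{jk}F_k\Big|^2,
\end{equation}
with the transposed formula for $\|N_\ell^*G\|^2$.
\end{lem}

The first term on the right of~\eqref{eq:rep} is deterministic. If $F,G$ are spread over a volume $R^d$, the second is a sum over $(R/\ell)^d$ nearly independent blocks. The third is nonlocal, but it is bounded by a sum of squares of nearly local quantities. This leads to the following estimates.

\begin{prop}[Main estimates]\label{prop:main}
In the setting of Lemma~\ref{lem:rep}, let $R\ge\ell\ge L_0$, $\nu:=(R/\ell)^d$, and $r\in\N$. Assume that $\|(F,G)\|_{\Ld^\infty}+R^{-d/2}\|(F,G)\|\le C_0$, and set
\begin{equation}\label{eq:S}
S:=\nu^{-1}\sum_{j,k}G_j:n^{\ell,r}_{jk}F_k.
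\end{equation}
Then $S$ is bounded and centered, and there is a random variable $0\le\Rc\lesssim_{C_0}r^d$ such that, for all $\beta<\infty$,
\begin{equation}\label{eq:dec}
\big|R^{-d}\langle G^\sharp,T_{\ell'}F^\sharp\rangle-R^{-d}\langle G^\sharp,M_\ell F\rangle-S\big|\le\Rc+O_{C_0,\beta}(r^{-\beta}).
\end{equation}
In addition, there is $C_1\lesssim_{C_0}1$ such that, for every $\Theta>C_1r^{4d}\omega(\ell)$,
\begin{enumerate}[(a)]
\item $\|S\|_{\psi_2}\le\Theta\nu^{-1/2}$;
\item $\log\E[\exp(\nu\Rc/\Theta^2)]\le\nu$;
\item $\log\E[e^{zS}]$ is holomorphic and bounded by $\nu$ on the disk $|z|\le\nu/\Theta$.
\end{enumerate}
\end{prop}

Iterating these estimates turns the qualitative convergence in Lemma~\ref{lem:T}(iii) into an almost optimal rate.

\begin{prop}[Fluctuation scaling]\label{prop:scaling}
For all $\eta>0$ we have $\omega(\ell)\lesssim_\eta\ell^{\eta-d/2}$ and $|M_\ell(0)|\lesssim_\eta\ell^{\eta-d}$.
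\end{prop}

To study a deviation of size $\delta$, we choose $\ell$ such that $\tau=\ell^{-d/2}$ is slightly larger than $\delta$. Each block then deviates by less than its typical fluctuation, so that the relevant tilt lies in the disk of item~(c), while the remainder is only of order $\tau^2$. To formalize this, let $V:=\e^{-d}$, fix $0<\eta\le\frac1{20}$, and write $\Lambda_X(z):=V^{-1}\log\E[e^{zVX}]$.

\begin{defin}
A \emph{$\tau$-splitting} of $\Phi_\e$ is a decomposition $\Phi_\e-\E[\Phi_\e]=S+\Ec$ into bounded centered random variables such that $\Lambda_S$ is holomorphic for $|z|\le\tau^{1+\eta}$, and
\begin{equation}\label{eq:split}
\sup_{|z|\le\tau^{1+\eta}}|\Lambda_S(z)|\le\tau^2,\qquad\Lambda_{|\Ec|}(\tau^\eta)\le\tau^2.
\end{equation}
\end{defin}

\begin{prop}[Existence of splittings]\label{prop:split}
There is $\tau_0>0$, depending on $\eta$ and on the norms of $F,G$ in the spaces below, such that the following hold.
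\begin{enumerate}[(i)]
\item If $F,G\in H^\infty$, a $\tau$-splitting exists whenever $V^{-(1-\eta)/2}\le\tau\le\tau_0$.
\item If $F,G\in\Ld^2\cap\Ld^\infty$ and $\tau_1>0$, then for $\e$ small enough there are $\tau$-splittings for all $\tau\in[\tau_1,\tau_0]$, such that
\[
\lim_{\e\downarrow0}V\Var[S]=\int_{\R^d}(GF^T):\Qc_\tau(GF^T)
\]
for some quadratic form $\Qc_\tau$ independent of $F,G,\tau_1$.
\end{enumerate}
\end{prop}

A single splitting gives little information on the third and higher cumulants. Comparing splittings at all scales shows that their total contribution is almost cubic.

\begin{lem}[Comparison of scales]\label{lem:comp}
Assume that $\tau_0^\eta\le\frac14$ and that $\Phi_\e$ has a $\tau$-splitting $S_\tau+\Ec_\tau$ for each $\tau\in[\tau_1,\tau_0]$. Set $v_\tau:=V\Var[S_\tau]$. Then, for all such $\tau$, and for all $z\in\mathbb C$ and $t\in\R$ with $|z|,|t|\le\tau^{1+2\eta}$,
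\begin{gather}
|\Lambda_{\Phi_\e-\E[\Phi_\e]}(t)-\Lambda_{S_\tau}(t)|\lesssim\tau^3,\label{eq:comp1}\\
v_\tau\lesssim1,\qquad|v_\tau-v_{\tau_1}|\lesssim\tau^{1-4\eta},\qquad|\Lambda_{S_\tau}(z)-\tfrac12v_\tau z^2|\lesssim\tau^{1-4\eta}|z|^2,\label{eq:comp2}
\end{gather}
with constants depending only on $\eta$ and $\tau_0$.
\end{lem}

Finally, we pass from generating functions to tails by Cram\'er's tilting argument~\cite{Cr,Pe}, in the following form.

\begin{lem}[Tails]\label{lem:tail}
There is a universal $c>0$ with the following property. Let $X$ be a bounded real random variable such that $K(z):=\log\E[e^{zX}]$ is holomorphic for $|z|\le\rho$, with $|K(z)-\frac12z^2|\le\theta|z|^2$, where $\theta,\frac1\rho\le c$. Then, for $-1\le y\le c\rho$,
\[
\Big|\log\frac{\Pm[X\ge y]}{\Psi(y)}\Big|\lesssim\theta(1+y^2)+\frac{1+|y|}\rho.
\]
\end{lem}

\section{Proof of the representation formula and of the main estimates}

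\subsection{Proof of Lemma~\ref{lem:D}: Cell functional}

The first part of~(i) is the triangle inequality. The second follows by adding competitors extended by zero. For the other items, fix $e=e_i$.

\step1 Proof of (ii).

\noindent Let $v_k\in H^1_0(Q)$ be such that $g_k:=A_k(e+\nabla v_k)-Ae$ is divergence-free in $Q$. By~\eqref{eq:H}, any weak limit $v$ of $v_k$ solves $\nabla\cdot A\nabla v=0$. Hence $v=0$ and $g_k\rightharpoonup0$. By the global Meyers estimate on a cube, $g_k$ is bounded in $\Ld^q(Q)$ for some $q>2$. Write $g_k=h_k+\nabla p_k$ with $h_k$ orthogonal to $\nabla H^1(Q)$. Then $p_k$ is harmonic and $\nabla p_k\rightharpoonup0$ in $\Ld^2(Q)$. Thus $\nabla p_k\to0$ locally uniformly, and therefore in $\Ld^{q'}(Q)$. It follows that $\int_Q|\nabla p_k|^2=\int_Qg_k\cdot\nabla p_k\to0$. Since
\[
A_k(e+\nabla v_k)-A_0e-h_k=(A-A_0)e+\nabla p_k,
\]
the claim follows.

\step2 Proof of (iii).

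\noindent Adding almost optimal competitors on the cubes of $\mathcal P_k$, we obtain a competitor $(v_k,h_k)$ on~$Q$ whose residual $s_k:=A_k(e+\nabla v_k)-A_0e-h_k$ satisfies $\int_Q|s_k|^2\le D(A_k,A_0;\mathcal P_k)+\frac1k$. Testing the definition of $s_k$ with $\nabla v_k$, which is orthogonal to $h_k$, shows that $\nabla v_k$ is bounded in $\Ld^2(Q)$. Then so is $h_k$. Both fields have zero average on each cube of $\mathcal P_k$ and vanish elsewhere, so they converge weakly to zero.

Let $w_k\in H^1_0(Q)$ solve $\nabla\cdot(A_k\nabla w_k+s_k)=0$. Then
\[
A_k(e+\nabla v_k+\nabla w_k)=A_0e+h_k+(s_k+A_k\nabla w_k)
\]
is divergence-free. Along a subsequence realizing the lower limit, \eqref{eq:H} identifies $(A-A_0)e$ with the weak limit of $s_k+(A_k-A)\nabla w_k$. We conclude by the energy estimate $\int_Q|\nabla w_k|^2\lesssim\int_Q|s_k|^2$.\qed

\subsection{Proof of Lemma~\ref{lem:T}: Coarse-grained commutators}\mbox{}

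\step1 Proof of (i).

\noindent Write $\Gamma_\ell=KK^*$, where $K$ has symbol $i(1-\chi_\ell)^{1/2}(\xi\cdot\bar\Aa\xi)^{-1/2}\xi$. Since $K^*\bar\Aa K=1-\chi_\ell$ and $K^*K\ge1-\chi_\ell$, the operator $1+K^*BK=\chi_\ell+K^*AK$ is coercive with constant $\lambda$. Hence
\[
(1+\Gamma_\ell B)^{-1}=1-K(1+K^*BK)^{-1}K^*B
\]
is uniformly bounded. The same holds with $B^T$ in place of $B$.

Let $A_k\to A$ in $\Xc$, $P_k:=T_\ell(A_k)F$, and $E_k:=F-\Gamma_\ell P_k$, so that $P_k=(A_k-\bar\Aa)E_k$. Using $\xi^T\bar\Aa\,\Gamma(\xi)=\xi^T$, we find
\[
\nabla\times E_k=\nabla\times F,\qquad\nabla\cdot A_kE_k=\nabla\cdot(\bar\Aa F+\chi_\ell P_k).
\]
Both are precompact in $H^{-1}_{\rm loc}$. By~\eqref{eq:H}, any weak limit $P$ of $P_k$ satisfies $P=B(F-\Gamma_\ell P)$, that is, $P=T_\ell(A)F$.

\step2 Proof of (ii) and (iii).

\noindent By scaling, $t^\ell_{jk}=t^1_{jk}(\Aa(\ell\cdot))$, where we display the dependence on the coefficient field. All derivatives of the symbol $\Gamma_1$ are bounded, and $B$ commutes with multiplication by $e^{i\zeta\cdot x}$. Therefore
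\[
\zeta\mapsto e^{-i\zeta\cdot x}(1+\Gamma_1B)^{-1}e^{i\zeta\cdot x}=(1+\Gamma_1(\cdot+\zeta)B)^{-1}
\]
is smooth in operator norm, with derivatives bounded uniformly in $A$. In other words, all iterated commutators of $(1+\Gamma_1B)^{-1}$ with $x$ are bounded. Hence, for all $\beta$ and $|e|=1$,
\[
\big\|(1+|\cdot-k|)^\beta(1+\Gamma_1B)^{-1}(\varphi^1_ke)\big\|\lesssim_\beta1,
\]
and similarly for $B^T$. This gives the first bound in~(ii). Together with the identity
\[
T_1(A)-T_1(A')=(1+B\Gamma_1)^{-1}(A-A')(1+\Gamma_1B')^{-1},
\]
it also gives $|t^1_{jk}(A)-t^1_{jk}(A')|\lesssim_\beta r^{-\beta}$ whenever $A=A'$ on $\{|x-j|<r\}$. The second bound in~(ii) follows.

By~(i) and qualitative homogenization, $t^\ell_{0k}\to t^1_{0k}(\bar\Aa)=0$ almost surely. By~(ii) and dominated convergence, $\sum_k\|t^\ell_{0k}\|_{\psi_2}\to0$, which implies~(iii).\qed

\subsection{Proof of Lemma~\ref{lem:rep}: Representation formula}

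We drop the subscript $\ell$ from $T,M,N$, and write $T':=T_{\ell'}$ and $\Pi:=\chi_{\ell/2}$. The symbol $\Pi$ equals $1$ on $\{|\xi|\le\frac1\ell\}$, which contains the support of $\Delta$, and it is supported inside $(-\frac\pi\ell,\frac\pi\ell)^d$. By the sampling theorem, $H\mapsto(\ell^{d/2}H(\ell j))_j$ is an isometry on functions with Fourier support in that cube, and $F=\sum_k\varphi^\ell_kF_k$ for $F\in\Hc_\ell$. Since $(\Pi H)(\ell j)=\ell^{-d}\int\varphi^\ell_jH$, we get
\[
(\Pi TF)(\ell j)=\sum_kt^\ell_{jk}F_k.
\]
This proves~\eqref{eq:sample}. It also shows that $\Pi\,\E[T]F$ and $MF$ have the same samples, hence coincide. Arguing likewise for the adjoint, we obtain
\[
\Pi TF=(M+N)F,\qquad\Pi T^*G=(M^*+N^*)G.
\]
From $B(1+\Gamma_\ell B)^{-1}=(1+B\Gamma_\ell)^{-1}B$ we deduce $T-T'=T\Delta T'=T'\Delta T$. Since $F^\sharp=(1+\Delta T)F-\Delta NF$, and similarly for $G^\sharp$, and since $\Delta$ is self-adjoint, this yields
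\[
T'F^\sharp=TF-T'\Delta NF,\qquad T'^*G^\sharp=T^*G-T'^*\Delta N^*G.
\]
Using these two identities in turn,
\begin{align*}
\langle G^\sharp,T'F^\sharp\rangle&=\langle G^\sharp,(M+N)F\rangle-\langle T'^*G^\sharp,\Delta NF\rangle\\
&=\langle G^\sharp,(M+N)F\rangle-\langle(M^*+N^*)G,\Delta NF\rangle+\langle N^*G,\Delta T'\Delta NF\rangle.
\end{align*}
As $G^\sharp-\Delta M^*G=G$, this is~\eqref{eq:rep}.\qed

\subsection{Proof of Proposition~\ref{prop:main}: Main estimates}

Constants may depend on $C_0$.

\step1 Reduction to local variables.

\noindent Set
\[
Y_j:=\sum_k\big(|n^{\ell,r}_{jk}|+|n^{\ell,r}_{kj}|\big),\qquad w_j:=\nu^{-1}\max_{|k-j|\le r}\big(|F_k|^2+|G_k|^2\big).
\]
By Lemma~\ref{lem:T}(ii), $Y_j\lesssim1$. Since conditioning does not increase the $\psi_2$ norm, we have $\|Y_j\|_{\psi_2}\le y:=CC_1^{-1}r^{-3d}\Theta$. As $\sum_j|F_j|^2=\ell^{-d}\|F\|^2\lesssim\nu$, and likewise for $G$,
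\[
w_j\lesssim\nu^{-1},\qquad\sum_jw_j\lesssim r^d.
\]
Let $U_j$ be the $j$th term in~\eqref{eq:S}, summed over $k$. Then $S=\sum_jU_j$, with $\E[U_j]=0$ and $|U_j|\le w_jY_j$. By Lemma~\ref{lem:T}(ii) and Schur's test, the array $n^\ell-n^{\ell,r}$ has operator norm $O_\beta(r^{-\beta})$ on square-summable sequences. Since $\Delta-\Delta T_{\ell'}\Delta$ is uniformly bounded, \eqref{eq:rep} and~\eqref{eq:sample} give~\eqref{eq:dec} with $\Rc:=C\sum_jw_jY_j^2$.

The pair $(U_j,Y_j)$ depends only on $\Aa|_{\{|x-\ell j|<2r\ell\}}$. Families of such pairs indexed by sets at distance at least $5r$ are therefore independent. We split $\Z^d$ into its $p:=(5r)^d$ residue classes modulo $5r$. Within each class the pairs are mutually independent, so H\"older's inequality gives, for any functions $X_j$ of $(U_j,Y_j)$,
\begin{equation}\label{eq:holder}
\E\Big[\prod_j|X_j|\Big]\le\prod_j\E[|X_j|^p]^{1/p}.
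\end{equation}

\step2 Proof of (a) and (b).

\noindent Hoeffding's inequality for independent sub-Gaussian variables, applied in each class, gives
\begin{equation}\label{eq:subg}
\|S\|_{\psi_2}\lesssim py\Big(\sum_jw_j^2\Big)^{1/2}\lesssim C_1^{-1}\Theta\nu^{-1/2}.
\end{equation}
Next, write $\nu\Rc/\Theta^2=\sum_js_jY_j^2/y^2$ with $s_j:=C\nu w_jy^2/\Theta^2$. For $C_1$ large we have $ps_j\le1$ and $\sum_js_j\le\nu$. Since $\E[e^{sY_j^2/y^2}]\le2^s$ for $0\le s\le1$, item~(b) follows from~\eqref{eq:holder}.

\step3 Proof of (c).

\noindent Let $|z|<3\nu/\Theta$ and $X_j:=e^{zU_j}-1$. Since $|zU_j|\lesssim Y_j/\Theta$ and $\sqrt p\,y\le\Theta$, we have $\E[|X_j|^p]^{1/p}\lesssim\sqrt p\,y/\Theta$. First restrict $j$ to a finite set. Call two sites adjacent if their distance is less than $5r$, and call a nonempty connected set a polymer. Two polymers are incompatible if their union is connected. Expanding the product and using independence, we see that $\E[\prod_j(1+X_j)]$ is the partition function of the polymer gas with activities $\zeta(P):=\E[\prod_{j\in P}X_j]$. By the Koteck\'y--Preiss criterion~\cite{KP}, it does not vanish if, for every polymer $P$,
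\[
\sum_{P'\text{ incompatible with }P}|\zeta(P')|\,e^{|P'|}\le|P|.
\]
A given site belongs to at most $(Cp)^n$ polymers of size $n$. By~\eqref{eq:holder}, the left-hand side is thus at most $Cp|P|\sum_{n\ge1}(Cp^{3/2}y/\Theta)^n$. Since $p^{5/2}y/\Theta\lesssim C_1^{-1}$, the criterion holds for $C_1$ large.

The series $\sum_jU_j$ converges uniformly, so by Hurwitz' theorem $\E[e^{zS}]$ has no zero for $|z|<3\nu/\Theta$. By~\eqref{eq:subg},
\[
\operatorname{Re}\log\E[e^{zS}]\le C|z|^2\|S\|_{\psi_2}^2\le\tfrac12\nu\qquad\text{for }|z|\le2\nu/\Theta.
\]
The Borel--Carath\'eodory inequality then yields~(c).\qed

\subsection{Proof of Proposition~\ref{prop:scaling}: Fluctuation scaling}

By Lemma~\ref{lem:T}(iii), there is $\ell_0\ge L_0$ such that the symbols $\Delta M_\ell$ and $\Delta M_\ell^*$ are bounded by $\frac12$ whenever $\ell_0\le\ell\le\ell'$. The maps $F\mapsto F^\sharp$ and $G\mapsto G^\sharp$ are then invertible on $\Hc_\ell$, with
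\begin{equation}\label{eq:inv}
\|F\|\le2\|F^\sharp\|,\qquad\|F\|_{\Ld^\infty}\lesssim\|\widehat{F^\sharp}\|_{\Ld^1},
\end{equation}
and likewise for $G$.

\step1 Recursion: for integers $\ell\ge\ell_0$, $\ell'\ge2\ell$, and $r\ge1$,
\begin{equation}\label{eq:rec}
\omega(\ell')\lesssim_\beta r^{8d}\big((\ell/\ell')^{d/2}\omega(\ell)+\omega(\ell)^2\big)+r^{-\beta}.
\end{equation}
The fields $F^\sharp=\varphi^{\ell'}_ke'$ and $G^\sharp=\varphi^{\ell'}_0e$ belong to $\Hc_\ell$. By~\eqref{eq:inv}, Proposition~\ref{prop:main} applies with $R=\ell'$ and $C_0\lesssim1$, and it gives
\[
\|e\cdot n^{\ell'}_{0k}e'\|_{\psi_2}\lesssim_\beta\Theta\nu^{-1/2}+\|\Rc\|_{\psi_2}+r^{-\beta}.
\]
By item~(b), $\Pm[\Rc\ge\Theta^2+s]\le e^{-\nu s/\Theta^2}$ for $s\ge0$. Since $\Rc\lesssim r^d$, this probability is also at most $\exp(-\nu s^2/(Cr^d\Theta^2))$. Hence $\|\Rc\|_{\psi_2}\lesssim\Theta^2+r^{d/2}\Theta\nu^{-1/2}$, and~\eqref{eq:rec} follows.

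\step2 Iteration.

\noindent Fix $0<s<\frac d2$ and $\kappa>0$ with $8d\kappa<\min\{s,\frac d2-s\}$. Let $K_0\ge4$ be large. By Lemma~\ref{lem:T}(iii), we may choose $\ell_1\ge\ell_0$ such that $\omega(\ell)\le K_0^{-3s}$ for all $\ell\ge\ell_1$. We claim that $\omega(\ell')\le(\ell_1/\ell')^s$ for all $\ell'\ge\ell_1$.

This holds for $\ell'\le K_0^3\ell_1$. For $\ell'=K^3\ell_1$ with $K>K_0$, we argue by induction and use~\eqref{eq:rec} with $\ell=\lceil K^2\ell_1\rceil$, $r=\lceil K^\kappa\rceil$, and $\beta=4s/\kappa$. This gives
\[
\omega(\ell')\le CK^{8d\kappa}\big(K^{-d/2-2s}+K^{-4s}\big)\le K^{-3s}
\]
if $K_0$ is large enough, since $C$ does not depend on $K_0$ or $\ell_1$.

\step3 Bound on the mean.

\noindent Take $\ell'=2\ell$ and $F,G\in\Hc_{4\ell}$. The symbol $\Delta$ vanishes on their Fourier supports, so $F^\sharp=F$ and $G^\sharp=G$. Taking the expectation of~\eqref{eq:rep}, and using~\eqref{eq:sample} and Minkowski's inequality,
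\[
|\langle G,(M_{2\ell}-M_\ell)F\rangle|\lesssim\Big(\sum_k\E[|n^\ell_{0k}|^2]^{1/2}\Big)^2\|F\|\|G\|\lesssim_\eta\ell^{\eta-d}\|F\|\|G\|.
\]
The last bound combines Step~2 with the decay in Lemma~\ref{lem:T}(ii). The symbols being continuous, we get $|M_{2\ell}(0)-M_\ell(0)|\lesssim_\eta\ell^{\eta-d}$. We conclude by dyadic summation and Lemma~\ref{lem:T}(iii).\qed

\subsection{Proof of Proposition~\ref{prop:split}: Existence of splittings}

Let $R:=\frac1\e$, $F_R:=F(\frac\cdot R)$, and $G_R:=G(\frac\cdot R)$, so that $\Phi_\e=R^{-d}\langle G_R,T_\infty F_R\rangle$. Choose
\[
\ell:=\lceil\tau^{-2/d}\rceil,\qquad\ell':=\infty,\qquad r:=\lceil\tau^{-\eta/(32d)}\rceil,\qquad\Theta:=\tau^{1-\eta/4}.
\]
Then $2^{-d}V\tau^2\le\nu\le V\tau^2$. By Proposition~\ref{prop:scaling}, this $\Theta$ is admissible in Proposition~\ref{prop:main} if $\tau_0$ is small enough.

\step1 Reduction to an approximation of the test fields.

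\noindent Assume that $\tilde F\in\Hc_\ell$ satisfies
\begin{equation}\label{eq:approx}
\|\tilde F\|_{\Ld^\infty}+R^{-d/2}\|\tilde F\|\lesssim1,\qquad R^{-d/2}\|\tilde F^\sharp-F_R\|\lesssim\Theta^2,
\end{equation}
and likewise for $\tilde G$. Let $S$ be given by~\eqref{eq:S} for $\tilde F,\tilde G$, and let $\Ec:=\Phi_\e-\E[\Phi_\e]-S$. Since $V\tau^{1+\eta}\le\nu/\Theta$, Proposition~\ref{prop:main}(c) gives the first bound in~\eqref{eq:split}.

By~\eqref{eq:dec} with $\beta$ large and the boundedness of $T_\infty$, we have $|\Ec|\le\Rc+\E[\Rc]+C\Theta^2$. Since $V\tau^\eta\le\nu/\Theta^2$, Proposition~\ref{prop:main}(b) and Jensen's inequality give $\E[\Rc]\le\Theta^2$ and $\Lambda_\Rc(\tau^\eta)\le\tau^\eta\Theta^2$. Thus $\Lambda_{|\Ec|}(\tau^\eta)\lesssim\tau^{2+\eta/2}$, which gives the second bound in~\eqref{eq:split} for small $\tau_0$.

\step2 Proof of (i).

\noindent Define $\tilde F,\tilde G$ by $\tilde F^\sharp=\chi_\ell F_R$ and $\tilde G^\sharp=\chi_\ell G_R$. The first bound in~\eqref{eq:approx} follows from~\eqref{eq:inv}. Since $\ell\le2R^{1-\eta}$ and $F\in H^\infty$, we also have $R^{-d/2}\|(1-\chi_\ell)F_R\|\lesssim_\beta(\ell/R)^\beta\lesssim R^{-d}\le\Theta^2$ for $\beta$ large.

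\step3 Proof of (ii).

\noindent Take $\tilde F:=\chi_\ell F_R$ and $\tilde G:=\chi_\ell G_R$. The first bound in~\eqref{eq:approx} is clear. By Plancherel's theorem, dominated convergence, and Proposition~\ref{prop:scaling},
\[
\lim_{R\uparrow\infty}R^{-d/2}\|\tilde F^\sharp-F_R\|=\|\Gamma M_\ell(0)F\|\lesssim\Theta^2.
\]
Only finitely many $\ell$ occur for $\tau\in[\tau_1,\tau_0]$, so~\eqref{eq:approx} holds for all of them when $\e$ is small.

For fixed $\ell$ and $i\in\Z^d$, the step function $x\mapsto\tilde F_{\lfloor Rx/\ell\rfloor+i}$ is uniformly bounded. It converges to $F$ in $\Ld^2$ as $R\uparrow\infty$: this is clear for $F\in C_c^\infty$, and extends by density and the sampling isometry. It thus converges in $\Ld^4$, and the same holds for $\tilde G$. In the expansion of $\Var[S]$, only quadruples of indices within distance $O(r)$ of each other contribute. By stationarity, we obtain the stated limit with
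\[
Z:\Qc_\tau Z:=\ell^d\sum_{j,k,k'}\E\big[(Z:n^{\ell,r}_{0k})(Z:n^{\ell,r}_{jk'})\big].\qed
\]

\subsection{Proof of Lemma~\ref{lem:comp}: Comparison of scales}

Write $\Lambda:=\Lambda_{\Phi_\e-\E[\Phi_\e]}$, $\Lambda_\tau:=\Lambda_{S_\tau}$, and $\rho_\tau:=\tau^{1+2\eta}$. For real $|t|\le\rho_\tau$ we have $|t|/\tau\le\tau^\eta$. H\"older's inequality with exponents $(\frac1{1-\tau},\frac1\tau)$ and~\eqref{eq:split} then give
\[
\Lambda(t)\le(1-\tau)\Lambda_\tau\big(\tfrac t{1-\tau}\big)+\tau^3,\qquad\Lambda_\tau((1-\tau)t)\le(1-\tau)\Lambda(t)+\tau^3.
\]
By Cauchy's estimate, $|\Lambda_\tau(z)|+|z\Lambda_\tau'(z)|\lesssim\tau^2$ for $|z|\le2\rho_\tau$. This proves~\eqref{eq:comp1}.

Let $P_\tau(z)=\sum_{k=2}^nc_k(\tau)z^k$ be the Taylor polynomial of $\Lambda_\tau$ of degree $n:=\lceil1/\eta\rceil$, so that $c_2(\tau)=\frac12v_\tau$. By~\eqref{eq:split}, $|c_k(\tau_0)|\lesssim1$, and
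\[
|\Lambda_\tau-P_\tau|\lesssim\tau^{2+n\eta}\le\tau^3\qquad\text{for }|z|\le\rho_\tau.
\]
For $\tau\le\tau'\le\min\{2\tau,\tau_0\}$, we deduce from~\eqref{eq:comp1} that $|P_\tau-P_{\tau'}|\lesssim\tau^3$ on $[-\rho_\tau,\rho_\tau]$. Norms on polynomials of degree at most $n$ being equivalent, this yields
\[
|c_k(\tau)-c_k(\tau')|\lesssim\tau^3\rho_\tau^{-k}=\tau^{3-k-2k\eta}.
\]
We sum these bounds dyadically, as in Campanato's characterization of H\"older spaces. For $k=2$ the exponent is positive, and we obtain the first two claims in~\eqref{eq:comp2}. For $k\ge3$ it is negative, and summing from $\tau$ to $\tau_0$ gives $|c_k(\tau)|\lesssim\tau^3\rho_\tau^{-k}$. Therefore $|\Lambda_\tau(z)-\frac12v_\tau z^2|\lesssim\tau^3$ for $|z|\le\rho_\tau$. The last claim follows by dividing by $z^2$ and applying the maximum principle.\qed

\subsection{Proof of Lemma~\ref{lem:tail}: Tails}

For $|z|\le\frac\rho2$, Cauchy's estimates give $|K''(z)-1|\lesssim\theta$ and $|K'''(z)|\lesssim\theta/\rho$, and $K'(0)=0$. For $0\le y\le c\rho$, there is thus $h=y(1+O(\theta))$ with $K'(h)=y$. Let $s^2:=K''(h)$, and let $\E_h$ denote expectation under the probability measure $e^{hX-K(h)}d\Pm$. For $|t|\le\frac\rho4$,
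\[
\E_h[e^{it(X-y)}]=\exp\big(-\tfrac12s^2t^2+O(\theta|t|^3/\rho)\big).
\]
By Esseen's smoothing inequality~\cite[Chapter~V]{Pe}, the tilted law of $X-y$ is within Kolmogorov distance $O(1/\rho)$ of the centered Gaussian law with variance $s^2$. With $H(u):=e^{u^2/2}\Psi(u)$, we infer
\[
\Pm[X\ge y]=e^{K(h)-hy}\,\E_h\big[e^{-h(X-y)}\mathds1_{X\ge y}\big]=e^{-y^2/2+O(\theta y^2)}\big(H(hs)+O(1/\rho)\big).
\]
Since $H(u)\gtrsim(1+u)^{-1}$ and $|(\log H)'(u)|\lesssim(1+u)^{-1}$ for $u\ge0$, the claim follows. For $-1\le y<0$, it follows directly from the Kolmogorov bound with $h=0$.\qed

\section{Proof of the main results}

\subsection{Proof of Theorem~\ref{th:ldp} and Corollary~\ref{cor:ldp}}

By Lemma~\ref{lem:D}(i), $I_\delta(A_1)\ge I_{\delta+|A_1-A_0|}(A_0)$. Hence
\begin{equation}\label{eq:lsc}
\liminf_{A_1\to A_0,\ \delta\downarrow0}I_\delta(A_1)\ge I(A_0),
\end{equation}
and $I$ is lower semicontinuous. By Lemma~\ref{lem:D}(ii) and qualitative homogenization, the probability in~\eqref{eq:I} tends to $1$ for $A_0=\bar\Aa$, so $I(\bar\Aa)=0$. Now fix $A\in\Xc$, and write $A_Q:=\fint_QA\in\Md$.

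\step1 Upper bound: with $\Oc$ running through neighborhoods of $A$,
\begin{equation}\label{eq:up}
\inf_\Oc\ \limsup_{\e\downarrow0}\e^d\log\Pm[\Aa_\e\in\Oc]\le-\Ic(A).
\end{equation}
Partition $(-n,n)^d$ into dyadic cubes $Q$ of side $2^{-n}$. Let $Q^-$ be the cube concentric to $Q$ with side $(1-\frac1n)2^{-n}$. By Lemma~\ref{lem:D}(ii), there is a neighborhood $\Oc$ of $A$ such that
\[
D(A',A_Q;Q^-)\le\int_Q|A-A_Q|^2+\tfrac1n|Q|\qquad\text{for all $A'\in\Oc$ and all $Q$}.
\]
For small $\e$, choose $L\in\N$ and $z_Q\in\Z^d$ such that $\e L\to2^{-n}$, and such that $\e(z_Q+Q_L)$ contains $Q^-$ and lies in $Q$ at distance at least $\e L_0$ from $\partial Q$. By Lemma~\ref{lem:D}(i) and scaling, $\Aa_\e\in\Oc$ implies for all $Q$,
\[
D(\Aa,A_Q;z_Q+Q_L)\le\delta_Q^2L^d,\qquad\delta_Q^2:=2\fint_Q|A-A_Q|^2+\tfrac Cn.
\]
These events are independent. By stationarity,
\[
\limsup_{\e\downarrow0}\e^d\log\Pm[\Aa_\e\in\Oc]\le-\sum_Q|Q|\,I_{\delta_Q}(A_Q).
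\]
For almost every $x$, the cube $Q$ containing $x$ satisfies $A_Q\to A(x)$ and $\delta_Q\to0$ as $n\uparrow\infty$. Fatou's lemma and~\eqref{eq:lsc} yield~\eqref{eq:up}.

\step2 Lower bound: for every open neighborhood $\Oc$ of $A$,
\begin{equation}\label{eq:low}
\liminf_{\e\downarrow0}\e^d\log\Pm[\Aa_\e\in\Oc]\ge-\Ic(A).
\end{equation}
We may assume $\Ic(A)<\infty$. As $\Ld^2_{\rm loc}$ convergence implies H-convergence, there is $U=(-n,n)^d$ such that, for all small $\theta>0$, every $A'\in\Xc$ with $\|A'-A\|_{\Ld^2(U)}\le2\theta$ lies in $\Oc$.

Partition $U$ into equal dyadic cubes $Q$, and let $\tilde A$ take the value $\tilde A_Q:=A(x_Q)$ on $Q$, where $x_Q\in Q$. Set $K:=\theta^{-2}(\Ic(A)+1)$. The average of $\int_U(I(\tilde A)+K|\tilde A-A|^2)$ over the points $x_Q$ equals
\[
\int_UI(A)+2K\sum_Q\int_Q|A-A_Q|^2,
\]
which is at most $\Ic(A)+\theta$ for a fine enough partition. We can thus choose the points so that
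\[
\int_UI(\tilde A)\le\Ic(A)+\theta,\qquad\|\tilde A-A\|_{\Ld^2(U)}\le\theta.
\]

Let $\delta>0$. For each $Q$, definition~\eqref{eq:I} provides an integer $L\ge\delta^{-2}$ with
\[
\Pm\big[D(\Aa,\tilde A_Q;Q_L)\le\delta^2L^d\big]\ge\exp\big(-L^d(I(\tilde A_Q)+\delta)\big).
\]
Consider the cubes $Q'=\e((L+L_0)z+Q_L)$, $z\in\Z^d$, that lie in $Q$ at distance at least $\e L_0$ from $\partial Q$. For small $\e$, they cover $Q$ up to a fraction $O(\delta^2)$. Let $\Omega_\e$ be the event that $D(\Aa_\e,\tilde A_Q;Q')\le\delta^2|Q'|$ for all $Q$ and all such $Q'$. By independence,
\[
\e^d\log\Pm[\Omega_\e]\ge-\Ic(A)-\theta-\delta|U|.
\]
By Lemma~\ref{lem:D}(iii), any limit point $A'$ of realizations of $\Aa_\e$ on $\Omega_\e$, as $\e\downarrow0$, satisfies $\int_U|A'-\tilde A|^2\lesssim\delta^2|U|$. For small $\delta$ it therefore belongs to $\Oc$. By compactness of $\Xc$, we get $\Omega_\e\subset\{\Aa_\e\in\Oc\}$ for small $\e$. Letting $\delta\downarrow0$ and $\theta\downarrow0$ proves~\eqref{eq:low}.

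\step3 Conclusion.

\noindent By~\eqref{eq:low}, equality holds in~\eqref{eq:up}, which shows that $\Ic$ is lower semicontinuous. The bound for open sets is~\eqref{eq:low}. Closed sets are compact, so the bound for them follows from~\eqref{eq:up} by a finite covering.

In Corollary~\ref{cor:ldp}, the pair of field and flux depends continuously on the coefficient field, by~\eqref{eq:H}. The contraction principle~\cite[Theorem~4.2.1]{DZ} gives a large deviation principle whose rate, at a pair $(E,q)$ satisfying the differential constraints, is $\inf\{\Ic(A):AE=q\text{ a.e.\ in }U\}$. Taking $A=\bar\Aa$ outside $U$ and a measurable selection of pointwise minimizers in $U$ gives the stated formula.\qed

\subsection{Proof of Theorem~\ref{th:cramer}}

Let $0<\eta\le\frac1{20}$, $\tau_1:=V^{-(1-\eta)/2}$, and $v:=V\Var[\Phi_\e]$. Constants may depend on $\eta,F,G$, and in Step~2 on $\sigma$.

\step1 Proof of~\eqref{eq:var}.

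\noindent For any $\tau$-splitting, \eqref{eq:split} and Markov's inequality give
\begin{equation}\label{eq:Etail}
\Pm\big[|\Ec|\ge(1+s)\tau^{2-\eta}\big]\le e^{-sV\tau^2},\qquad s\ge0.
\end{equation}
For $\tau=\tau_1$ we have $V\tau_1^2\ge1$ and $V^{1/2}\le\tau_1^{-1-2\eta}$, so that $(V\E[\Ec^2])^{1/2}\lesssim\tau_1^{1-3\eta}$. Combining this with Proposition~\ref{prop:split}(i) and Lemma~\ref{lem:comp}, we obtain, for every $\tau\in[\tau_1,\tau_0]$ and every $\tau$-splitting,
\begin{equation}\label{eq:vtau}
\big|V\Var[S]-v\big|\lesssim\tau^{1-4\eta},\qquad|\Lambda_S(z)-\tfrac12vz^2|\lesssim\tau^{1-4\eta}|z|^2\quad\text{for }|z|\le\tau^{1+2\eta}.
\end{equation}
In particular, for the splittings of Proposition~\ref{prop:split}(ii),
\[
\limsup_{\e\downarrow0}\Big|v-\int(GF^T):\Qc_\tau(GF^T)\Big|\lesssim\tau^{1-4\eta}.
\]
As $\tau$ is arbitrarily small, $v$ converges as $\e\downarrow0$. Take $F=\zeta\Id$ and $G=\zeta Z$, with a fixed $\zeta\in C_c^\infty$ such that $\int\zeta^4=1$, and with $Z\in\R^{d\times d}$. The limit of $v$ is then a nonnegative quadratic form $Z:\Qc Z$, independent of $\eta$, and
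\begin{equation}\label{eq:Qtau}
|\Qc_\tau-\Qc|\lesssim\tau^{1-4\eta}.
\end{equation}
This implies~\eqref{eq:var} for all $F,G$.

\step2 Proof of~\eqref{eq:cramer}.

\noindent Let $\delta=(1+x)V^{-1/2}$ be small. Then $\e$ is small, so $v\ge\frac12\sigma^2$. Take a $\tau$-splitting with $\tau:=\delta^{1-4\eta}\in[\tau_1,\tau_0]$, and set $X:=(V/v)^{1/2}S$. By~\eqref{eq:vtau}, Lemma~\ref{lem:tail} applies to $X$ with
\[
\theta\lesssim\tau^{1-4\eta}\le\delta^{1-8\eta},\qquad\rho=(vV)^{1/2}\tau^{1+2\eta}\gtrsim(1+x)\delta^{-2\eta}.
\]
Set $s:=2(V/v)^{1/2}\tau^{2-\eta}\lesssim(1+x)\delta^{1-9\eta}$. By~\eqref{eq:Etail}, the probability in~\eqref{eq:cramer} lies between
\[
\Pm[X\ge x+s]-e^{-V\tau^2}\qquad\text{and}\qquad\Pm[X\ge x-s]+e^{-V\tau^2}.
\]
Since $|\log\Psi(x\pm s)-\log\Psi(x)|\lesssim(1+x)s$, Lemma~\ref{lem:tail} gives
\[
\Big|\log\frac{\Pm[X\ge x\pm s]}{\Psi(x)}\Big|\lesssim(1+x)^2\delta^{1-9\eta}+\delta^{2\eta}\lesssim\delta^{2\eta}+x^2\delta^{1-10\eta}.
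\]
In particular $\Pm[X\ge x\pm s]\ge e^{-C(1+x)^2}$, whereas $V\tau^2=(1+x)^2\delta^{-8\eta}$. The terms $e^{-V\tau^2}$ thus cause a relative error $O(\delta)$. Replacing $\eta$ by $\frac\eta2$, we obtain~\eqref{eq:cramer}.\qed

\subsection{Proof of Theorem~\ref{th:rate}}\label{sec:rate}\mbox{}

\step1 Convexity of $J$.

\noindent Let $A^0,A^1\in\Md$ and $\theta\in(0,1)$. Let $A_k$ equal $\bar\Aa$ outside $Q_1$. In $Q_1$, let it be a $\frac1k$-periodic function of $x_1$ taking the values $A^0,A^1$ in proportions $1-\theta,\theta$. A subsequence converges to some $A_*\in\Xc$, equal to $\bar\Aa$ outside $Q_1$. For $e\in\R^d$, the field $E_k:=e-\Gamma(e_1)W(A_k)e$ is curl-free in $Q_1$. It satisfies $(A_k-\bar\Aa)E_k=W(A_k)e$, so that
\[
A_kE_k=\bar\Aa e+(\Id-\bar\Aa\Gamma(e_1))W(A_k)e
\]
has constant first component, and is divergence-free in $Q_1$. Set $\bar W:=(1-\theta)W(A^0)+\theta W(A^1)$. By~\eqref{eq:H}, we get $(A_*-\bar\Aa)(\Id-\Gamma(e_1)\bar W)=\bar W$, that is, $W(A_*)=\bar W$ in $Q_1$. The lower semicontinuity of $\Ic$ now reads
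\[
J(\bar W)\le(1-\theta)I(A^0)+\theta I(A^1).
\]
Thus $J$ is convex. It is also lower semicontinuous, with $J(0)=0$.

\step2 Expansion of a pressure.

\noindent For $Z\in\R^{d\times d}$, let $\Phi^Z(A):=\langle\mathds1_{Q_1}Z,T(A)\mathds1_{Q_1}\Id\rangle$. This function is continuous on $\Xc$, and $\Phi^Z(\bar\Aa)=0$. Hence $\E[\Phi^Z(\Aa_\e)]\to0$, and Varadhan's lemma~\cite[Theorem~4.3.1]{DZ} gives
\begin{equation}\label{eq:press}
P(Z):=\lim_{\e\downarrow0}V^{-1}\log\E\big[e^{V\Phi^Z(\Aa_\e)}\big]=\sup_{A\in\Xc}\big(\Phi^Z(A)-\Ic(A)\big).
\end{equation}
For $|Z|=1$ and $\tau\le\tau_0$, apply Proposition~\ref{prop:split}(ii) and Lemma~\ref{lem:comp} with $\tau_1=\tau$ and $t=\tau^{1+2\eta}$. Letting $\e\downarrow0$ and using~\eqref{eq:Qtau}, we find $P(tZ)=\frac12t^2Z:\Qc Z+O_\eta(\tau^3)$, uniformly in $Z$. Since $\eta$ is arbitrary, this means that
\begin{equation}\label{eq:Pexp}
P(Z)=\tfrac12Z:\Qc Z+O_\eta(|Z|^{3-\eta})\qquad\text{as }Z\to0,\text{ for all }\eta>0.
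\end{equation}

\step3 Proof of (i) and (ii).

\noindent We have $T(A)=B-B(\Gamma-\Gamma T(A)\Gamma)B$. By~\eqref{eq:W}, we also have $|W(A)-B|\lesssim|B|^2$ and $|B|\lesssim|W(A)|$ pointwise. Hence
\[
\Big|\Phi^Z(A)-\int_{Q_1}Z:W(A)\Big|\le C|Z|\int_{Q_1}|W(A)|^2.
\]
We insert this in~\eqref{eq:press}, using for the lower bound fields that are constant in $Q_1$ and equal to $\bar\Aa$ outside. With $Y$ running through the bounded set $W(\Md)$, we get
\begin{equation}\label{eq:sand}
\sup_Y\big(Z:Y-C|Z||Y|^2-J(Y)\big)\le P(Z)\le\sup_Y\big(Z:Y+C|Z||Y|^2-J(Y)\big).
\end{equation}
Choose $Z=cY$ in the first inequality, with $c>0$ small. Since $P(Z)\lesssim|Z|^2$, this gives $J(Y)\gtrsim|Y|^2$ for small $Y$, and then for all $Y$ by convexity. Item~(i) follows.

For small $Z$, the suprema in~\eqref{eq:sand} and the one defining $J^*(Z)$ can therefore be restricted to $|Y|\lesssim|Z|$. Thus $|P(Z)-J^*(Z)|\lesssim|Z|^3$, and~\eqref{eq:Pexp} gives the expansion of $J^*$.

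Assume now that $\Qc$ is positive definite on $\mathbb S$. Since H-limits of symmetric fields are symmetric, Theorem~\ref{th:ldp} shows that $J=\infty$ outside $\mathbb S$. By convex duality,
\[
J(Y)=\sup_{Z\in\mathbb S}\big(Z:Y-J^*(Z)\big),\qquad Y\in\mathbb S.
\]
For small $Y\ne0$, the concave function in this supremum vanishes at $Z=0$ and is negative on a sphere $|Z|=C|Y|$. We may thus restrict to $|Z|\le C|Y|$, which yields $J(Y)=\frac12Y:\Qc^{-1}Y+O_\eta(|Y|^{3-\eta})$. Taking $Y=W(\bar\Aa+B)=B+O(|B|^2)$ proves~(ii). Note that $\bar\Aa+B\in\Md$, since $J(Y)$ is finite and $W$ is injective.

\step4 Proof of (iii).

\noindent Let $\Omega_L(A,\delta)$ denote the event in~\eqref{eq:I} with $A_0=A$. For a stationary ergodic law $\Qm$, Lemma~\ref{lem:D}(ii) gives $\Qm[\Omega_L(\bar\Aa(\Qm),\delta)]\to1$. For any event $\Omega$ that depends on $Q_L$ only, $\Qm[\Omega]\log(1/\Pm[\Omega])$ is at most $\log2$ plus the relative entropy of $\Qm$ on $Q_L$. Hence $I(\bar\Aa(\Qm))\le\mathrm h(\Qm)$. By lower semicontinuity, $I(A)$ is bounded above by the right-hand side of the entropy formula.

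Conversely, assume that $\Pm[\Omega_L(A,\delta)]>0$. Fill the cubes $Lz+Q_L$, $z\in\Z^d$, with independent copies of $\Aa|_{Q_L}$ conditioned on $\Omega_L(A,\delta)$, and apply an independent uniform shift in $\{0,\dots,L-1\}^d$. The resulting law $\Qm$ is stationary and ergodic. By convexity of relative entropy, $\mathrm h(\Qm)\le-L^{-d}\log\Pm[\Omega_L(A,\delta)]$. By Lemma~\ref{lem:D}(iii), $|\bar\Aa(\Qm)-A|\lesssim\delta$. This proves the reverse inequality.

Next, let the single-site law have finite support $\mathbb K$, with all probabilities at least $p>0$. If $I(A)<\infty$, then by~\eqref{eq:low} the field equal to $A$ in $Q_1$ and to $\bar\Aa$ outside is a limit of $\mathbb K$-valued fields. Conversely, let $A$ belong to the G-closure. Every $\mathbb K$-valued field is an $\Ld^2_{\rm loc}$ limit of $\mathbb K$-valued checkerboards of mesh $\frac1L$. Hence $A$ is the H-limit on $Q_1$ of such checkerboards along some sequence $L\uparrow\infty$. By Lemma~\ref{lem:D}(ii), for every $\delta>0$ we eventually have $\Pm[\Omega_L(A,\delta)]\ge p^{L^d}$ along this sequence. Thus $I(A)\le\log\frac1p$.

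\step5 Proof of the first item of Remark~\ref{rem:main}.

\noindent Let the phases be $\alpha_0\Id$ and $\alpha_1\Id$, with $\alpha_0<\alpha_1$. Change each cell of phase $\alpha_1$ into phase $\alpha_0$ independently with probability $t$. The new law has relative entropy $O(t^2)$ per site. By cubic symmetry, its homogenized matrix has the form $\bar\Aa-s_t\Id$. We test the variational formula for this matrix with the corrector $\phi$ of $\Aa$ in the direction $e_1$, and obtain
\[
s_t\ge t(\alpha_1-\alpha_0)\,\E\Big[\int_{Q_1}\mathds1_{\Aa=\alpha_1\Id}\,|e_1+\nabla\phi|^2\Big].
\]
The expectation is positive: otherwise $\bar\Aa e_1=\alpha_0e_1$, contradicting the harmonic mean bound. Hence $I(\bar\Aa-s_t\Id)\lesssim t^2\lesssim s_t^2$ by Step~4, and $s_t\to0$ as $t\downarrow0$ by~(i). For $Z\in\R^{d\times d}$ and $K\in\R$, we infer
\[
J^*(-Ks_tZ)\ge-Ks_t\,Z:W(\bar\Aa-s_t\Id)-Cs_t^2=s_t^2\big(K\tr Z-C+o(1)\big).
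\]
By~(ii), this gives $\frac12K^2Z:\Qc Z\ge K\tr Z-C$. Optimizing in $K$ yields $Z:\Qc Z\gtrsim(\tr Z)^2$.\qed

\begin{thebibliography}{99}

\bibitem{AKM} S.~Armstrong, T.~Kuusi, and J.-C.~Mourrat. The additive structure of elliptic homogenization. \emph{Invent. Math.}, 208:999--1154, 2017.

\bibitem{AKMbook} S.~Armstrong, T.~Kuusi, and J.-C.~Mourrat. \emph{Quantitative stochastic homogenization and large-scale regularity}. Springer, 2019.

\bibitem{AS} S.~Armstrong and C.~Smart. Quantitative stochastic homogenization of convex integral functionals. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 49:423--481, 2016.

\bibitem{BGL} G.~Bal, R.~Ghanem, and I.~Langmore. Large deviation theory for a homogenized and ``corrected'' elliptic ODE. \emph{J. Differential Equations}, 251:1864--1902, 2011.

\bibitem{Cr} H.~Cram\'er. Sur un nouveau th\'eor\`eme-limite de la th\'eorie des probabilit\'es. \emph{Actualit\'es Sci. Indust.}, 736:5--23, 1938.

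\bibitem{DM} G.~Dal Maso and L.~Modica. Nonlinear stochastic homogenization and ergodic theory. \emph{J. Reine Angew. Math.}, 368:28--42, 1986.

\bibitem{DeZ} P.~H.~Dederichs and R.~Zeller. Variational treatment of the elastic constants of disordered materials. \emph{Z. Physik}, 259:103--116, 1973.

\bibitem{DZ} A.~Dembo and O.~Zeitouni. \emph{Large deviations techniques and applications}. Springer, second edition, 1998.

\bibitem{DFG} M.~Duerinckx, J.~Fischer, and A.~Gloria. Scaling limit of the homogenization commutator for Gaussian coefficient fields. \emph{Ann. Appl. Probab.}, 32:1179--1209, 2022.

\bibitem{DGO1} M.~Duerinckx, A.~Gloria, and F.~Otto. The structure of fluctuations in stochastic homogenization. \emph{Comm. Math. Phys.}, 377:259--306, 2020.

\bibitem{DGO2} M.~Duerinckx, A.~Gloria, and F.~Otto. Robustness of the pathwise structure of fluctuations in stochastic homogenization. \emph{Probab. Theory Related Fields}, 178:531--566, 2020.

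\bibitem{Fi} J.~Fischer. The choice of representative volumes in the approximation of effective properties of random materials. \emph{Arch. Ration. Mech. Anal.}, 234:635--726, 2019.

\bibitem{GN} A.~Gloria and J.~Nolen. A quantitative central limit theorem for the effective conductance on the discrete torus. \emph{Comm. Pure Appl. Math.}, 69:2304--2348, 2016.

\bibitem{GO} A.~Gloria and F.~Otto. The corrector in stochastic homogenization: optimal rates, stochastic integrability, and fluctuations. arXiv:1510.08290.

\bibitem{GuM} Y.~Gu and J.-C.~Mourrat. Scaling limit of fluctuations in stochastic homogenization. \emph{Multiscale Model. Simul.}, 14:452--481, 2016.

\bibitem{JKO} V.~V.~Jikov, S.~M.~Kozlov, and O.~A.~Oleinik. \emph{Homogenization of differential operators and integral functionals}. Springer, 1994.

\bibitem{KP} R.~Koteck\'y and D.~Preiss. Cluster expansion for abstract polymer models. \emph{Comm. Math. Phys.}, 103:491--498, 1986.

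\bibitem{Ko} S.~M.~Kozlov. The averaging of random operators. \emph{Mat. Sb.}, 109(151):188--202, 1979.

\bibitem{Mi} G.~W.~Milton. \emph{The theory of composites}. Cambridge University Press, 2002.

\bibitem{No} J.~Nolen. Normal approximation for a random elliptic equation. \emph{Probab. Theory Related Fields}, 159:661--700, 2014.

\bibitem{PV} G.~C.~Papanicolaou and S.~R.~S.~Varadhan. Boundary value problems with rapidly oscillating random coefficients. In \emph{Random fields (Esztergom, 1979)}, pages 835--873. North-Holland, 1981.

\bibitem{Pe} V.~V.~Petrov. \emph{Sums of independent random variables}. Springer, 1975.

\bibitem{Ta} L.~Tartar. \emph{The general theory of homogenization}. Springer, 2009.

\end{thebibliography}

\end{document}
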